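\documentclass{article}
\usepackage{amsmath,amssymb}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\B{{\mathbb B}}
\def\g{{\mathfrak g}}
\def\kg{{\mathfrak k}}
\def\cI{{\mathcal I}}
\def\cM{{\mathcal M}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\tr{{\rm Tr}}
\def\dv{\bar\partial}
\def\pf{\noindent{\bf Proof: }}
\def\qed{\hfill\vrule height6pt width6pt depth0pt \bigskip}

\newtheorem{thry}{Theorem}[subsection]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{lm}[thry]{Lemma}
\newtheorem{co}[thry]{Corollary}
\newtheorem{dt}[thry]{Definition}
\newtheorem{re}[thry]{Remark}

\title{K\"ahler compactifications of the moduli spaces\\ of non-abelian monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\setcounter{section}{-1}
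\section{Introduction}

The purpose of this article is to show that the moduli spaces of non-abelian
monopoles on a compact K\"ahler surface have K\"ahler compactifications, for
every compact symmetry group and every representation.

In [T1] Teleman introduced the $G$-monopole equations and described the moduli
space of $PU(2)$-monopoles on a K\"ahler surface. It has two branches, whose
irreducible parts are moduli spaces of stable oriented pairs ([T1], Theorem
2.3.1 and Corollary 2.3.3). This description does not cover the Uhlenbeck
compactification [T2], although in the example which closes [T1] the
compactification turns out to be a projective cone.

Let $(X,\omega)$ be any compact K\"ahler surface, $G$ any compact Lie group and
$V$ any unitary representation. Let $\cM$ be the corresponding monopole moduli
space and $\cI\supset\cM$ the space of ideal monopoles. We make no assumption
about reductions or obstructions, and we prove:
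\begin{enumerate}
\item $\cI$ is a complex space, whose structure extends the one given by the
Kobayashi-Hitchin correspondence (Theorem 2.5.3).
\item The $L^2$-metric extends to $\cI$ with continuous plurisubharmonic
potentials, and its class contains a K\"ahler metric (Theorem 3.1.2).
\item $\cM$ and $\cI$ are Zariski open in a \underline{compact}
\underline{K\"ahler} space $\hat\cI$ (Theorem 3.2.1). For $PU(r)$-monopoles and
for instantons, $\hat\cI=\cI$.
\item If $X$ is projective, then $\hat\cI$ is projective for
\underline{every} K\"ahler metric on $X$, even one with transcendental class
(Theorem 3.3.3).
\end{enumerate}
Our complex spaces are reduced and weakly normal, so we do not keep track of
nilpotents. As in [T1], the fixed connection which enters the equations is
assumed to be integrable.

The closest earlier results concern instantons, that is, $V=0$. For integral
K\"ahler classes, algebraic structures on the Uhlenbeck compactification were
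obtained by Li [Li] and by Greb, Sibley, Toma and Wentworth [GSTW]. For general
K\"ahler surfaces the existence of a complex structure was conjectured in [BTT].
Zhou [Z] has recently realized Uhlenbeck limits in flat families, and lists this
conjecture as open. The stronger statement that the $L^2$-metric extends and
makes a compactification into a K\"ahler space is Conjecture 2 of [T3]. The
metric was known to extend as a current in certain situations ([T3], [BS]), and
compact smooth moduli spaces of sheaves on K3 surfaces are treated in [LS].
The case $V=0$ of our results proves both conjectures for surfaces, the second
one in the sense of continuous potentials. For monopoles on polarized surfaces,
projective compactifications of Gieseker type are constructed in [OST] and
[KMT].

The article has three parts. The first one contains the decoupling and the
compactness statement. In the second we construct charts at ideal points. We
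remove small balls around the bubbles, and observe that a holomorphic structure
on a spherical shell has a normal form which is an explicit function of ADHM
data. The third part deals with the K\"ahler metric. Here the main idea is to
write $\omega=\omega'+i\partial\dv\rho$ with $\omega'=0$ near the bubbles. The
form $\omega'$ contributes a Donaldson functional which does not see the
bubbles, and $\rho$ contributes its integral against the curvature measure,
which is continuous in the Uhlenbeck topology.

Several ideas are borrowed. The use of monads to model the ends goes back to
Donaldson [D3]. Local GIT models at reducible bundles are found in [BuS], and
the finite dimensional reduction in Lemma 2.4.2 is of the type used in [Sz].
The bound in Proposition 1.2.2 generalizes the one for Vafa-Witten fields in
[C], and the definition of $\hat\cI$ imitates the compactification of Higgs
moduli spaces in [Ha].

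\section{$G$-monopoles on K\"ahler surfaces}

\subsection{Decoupling the equations}

Let $(X,\omega)$ be a compact connected K\"ahler surface. As in [LT], we fix a
closed subgroup $\hat G\subset U(N)$, a closed normal subgroup $G\subset\hat G$,
a unitary $\hat G$-module $V$, and a $\hat G/G$-bundle $P_0$ with an integrable
connection $A_0$. An \underline{oriented} \underline{bundle} is a $\hat
G$-bundle $P$ with an identification $P/G=P_0$. All connections are required to
induce $A_0$, and all isomorphisms to induce the identity of $P_0$. Thus the
gauge group has fibre $G$, and the complex gauge group has fibre $G^\C$.

Let $E$, ${\bf V}$, $\g_P$ be the associated bundles with fibres $\C^N$, $V$,
$\g$. We use the trace metric of $u(N)$. We denote by $F_A^0$ the
$\g$-component of the curvature and, for any unitary $G$-module, by
$(\cdot)_0$ the adjoint of the representation of $\g^\C$. After rescaling the
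spinor, the monopole equations for $A$ and
$\varphi+\alpha\in A^0({\bf V})\oplus A^{02}({\bf V})$ are
$$
\left\{\begin{array}{rcl}
\dv_A\varphi+\dv_A^*\alpha&=&0\\
F_A^{02}&=&c\,(\alpha\otimes\bar\varphi)_0\\
i\Lambda F_A^0+(\varphi\otimes\bar\varphi-\alpha\otimes\bar\alpha)_0&=&0\ ,
\end{array}\right.\eqno{(SW)}
$$
where $c>0$ depends only on conventions. Let $\cM$ be their moduli space.

\medskip
\noindent{\bf Examples:}\\
1. $(\hat G,G,V)=(U(r),SU(r),\C^r)$ with $r\geq2$ gives the $PU(r)$-monopole
equations. For $r=2$ these are the equations $SW^\sigma_a$ of [T1].\\
2. If $-{\rm id}\in G\subset U(V)$, let $\hat G=G\times_{\Z_2}S^1$ act on $V$ by
$\lambda g$, embed it by $(\lambda g,\lambda^{-1}g)$, and let $P_0$ be the frame
bundle of $K_X$. This gives the $G$-monopole equations $SW^\sigma$ of [T1].\\
3. $V=0$ gives instantons, and $\hat G=G$, $V=\g^\C$ gives the Vafa-Witten
equations.

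\begin{dt} Put $W:={\bf V}\oplus(K_X\otimes{\bf V}^\vee)$. A
\underline{holomorphic} \underline{pair} $y=(A,\Phi)$ consists of an integrable
connection and a holomorphic section $\Phi=(\varphi,\psi)$ of $W$ such that
$\psi(\xi\varphi)=0$ for all $\xi\in\g_P$. It is a \underline{monopole} if
$$m(y):=i\Lambda F_A^0+(\Phi\otimes\bar\Phi)_0=0\ .$$
\end{dt}

\begin{pr} $(A,\varphi+\alpha)$ solves $(SW)$ iff $(A,(\varphi,\bar\alpha))$ is
a monopole.
\end{pr}
\pf We use Witten's argument [W]. Apply $\dv_A$ to the first equation and take
the scalar product with $\alpha$. By the second equation, the result is
$c\|(\alpha\otimes\bar\varphi)_0\|^2+\|\dv_A^*\alpha\|^2=0$. So all terms in the
first two equations vanish. The converse is clear.\qed

The infinitesimal complex gauge action is $d_y\xi=(-\dv_A\xi,\xi\Phi)$. For
Hermitian $\xi$ one has
$$\frac{d}{dt}\langle m(e^{t\xi}y),\xi\rangle=2\|d_{e^{t\xi}y}\xi\|^2 .$$
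Hence monopoles in the same complex orbit are unitarily equivalent, and the
automorphism group of a monopole is the complexification $K^\C$ of its unitary
stabilizer $K$. By the universal Kobayashi-Hitchin correspondence ([M], [LT]),
the orbits which contain a monopole are those of the polystable pairs.

An element $\xi\in i\kg$ is parallel. If $E_t\subset E$ are its eigenbundles,
the form $\frac1{2\pi}\tr(iF_A\xi)$ represents the class
$c(\xi):=\sum_t t\,c_1(E_t)\in NS(X)_\R$. Since $\xi\Phi=0$ and $m(y)=0$,
\begin{equation}\label{zero}
c(\xi)\cdot[\omega]=0\ .
\end{equation}

\subsection{Ideal monopoles}

Put $\nu_A:=\frac1{8\pi^2}\tr(F_A\wedge F_A)$.

\begin{dt} An \underline{ideal} \underline{pair} $x=(y,Z)$ consists of a
holomorphic pair on an oriented bundle which is isomorphic to $P$ outside a
finite set, and an effective $0$-cycle $Z$, such that the measure
$\nu_x:=\nu_A+Z$ has total mass $-{\rm ch}_2(P\times_{\hat G}\C^N)$. It is an
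\underline{ideal} \underline{monopole} if $y$ is a monopole.
\end{dt}

The set $\cI$ of isomorphism classes of ideal monopoles carries the usual
metrizable Uhlenbeck topology ([DK], 4.4). Thus $x_j\to x$ if
$\nu_{x_j}\to\nu_x$ weakly and, after bundle isomorphisms, $y_j\to y$ smoothly
on compact subsets of the complement of $Z$. The Uhlenbeck closure
$\overline\cM$ is the closure of $\cM$ in $\cI$.

Choose $e_0$ such that the $G$-invariant polynomials on $V\oplus V^\vee$ are
generated in degrees $\leq e_0$. The holomorphic bundles $(S^eW)^G$ depend only
on $(P_0,A_0)$. The invariant parts of the powers $\Phi^e$ define a continuous
\underline{Hitchin} \underline{map}
$$h:\cI\longrightarrow\bigoplus_{e=1}^{e_0}H^0\big((S^eW)^G\big)=:\C^d .$$

\begin{pr} The map $h$ is proper, also when the K\"ahler metric varies in a
compact family. In particular $\cI$ is locally compact. For $PU(r)$-monopoles
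$h=0$, so $\cI$ is compact.
\end{pr}
\pf By [KN], the origin is the only zero of the moment map at which all
invariants of positive degree vanish. By homogeneity we get pointwise
$|\Phi|^2\leq C(|(\Phi\otimes\bar\Phi)_0|+1)$ on every set where $h$ is bounded.
The Weitzenb\"ock formula gives
$$\tfrac12d^*d|\Phi|^2\leq C|\Phi|^2-|(\Phi\otimes\bar\Phi)_0|^2 .$$
At a maximum of $|\Phi|$ the two inequalities bound $\sup|\Phi|$. Hence
$\sup|F_A^+|$, $\|F_A\|_{L^2}$ and $\deg Z$ are bounded.

From here on the standard argument ([DK], 4.4; [T2], section 4) applies to any
group. By [U1] and elliptic regularity, a subsequence converges smoothly outside
a finite set. By [U2] the limit connection extends, in Coulomb gauge, with class
$L^2_1$. Since $F^+$ and the spinor are bounded, elliptic regularity shows that
the extended solution is smooth. The masses lost at the exceptional points are
integers by Chern-Weil theory, and are non-negative because $F^+$ is bounded.

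In the $PU(r)$-case $\varphi\otimes\psi$ is scalar and has rank $\leq1$. So
$\varphi=0$ or $\psi=0$, and all invariants vanish.\qed

\section{The complex structure}

\subsection{Holomorphic structures on a spherical shell}

Fix $k=6$. For a holomorphic bundle on a compact domain with smooth boundary,
let $C^q$ be the Hilbert space of $(0,q)$-forms $a$ with $a,\dv a\in L^2_k$, and
let $Z^1\subset C^1$ be the subspace of closed forms. For an endomorphism
bundle, $C^0$ is a Banach algebra and the $C^q$ are modules over it. We begin
with the trivial line bundle on $\Sigma:=\{1\leq|z|\leq2\}\subset\C^2$. Put
$$\zeta:=\frac{\bar z}{|z|^2}\ ,\qquad
\theta:=\zeta_1\dv\zeta_2-\zeta_2\dv\zeta_1
=\frac{\bar z_1d\bar z_2-\bar z_2d\bar z_1}{|z|^4}\ .$$
Both extend smoothly to $\P^2\setminus\{0\}$. Let $\cH$ be the space of forms
$f(\zeta)\theta\in L^2_k(\Sigma)$ with $f$ holomorphic on the open unit ball.

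\begin{lm} On $\Sigma$ one has $\dv C^1=C^2$ and $Z^1=\dv C^0\oplus\cH$. The
projection $\gamma_0:Z^1\to\cH$ is bounded, and it kills every form which is
exact near some sphere $|z|={\rm const}$.
\end{lm}
\pf For the first assertion, extend a $(0,2)$-form with compact support and use
the Newton potential.

The fields $R=\bar z_1\partial_{\bar z_1}+\bar z_2\partial_{\bar z_2}$ and
$L=z_1\partial_{\bar z_2}-z_2\partial_{\bar z_1}$ span $T^{01}$ and satisfy
$LR=(R+1)L$. A form $a$ is closed iff $(R+1)a(L)=La(R)$. Since $\theta(R)=0$,
$\theta(L)=|z|^{-2}$ and $R\zeta=0$, we have $\cH\subset Z^1$.

Decompose functions on each sphere into the spaces $H^{p,q}$ of harmonic
polynomials of bidegree $(p,q)$. With $t=\log|z|$, the field $R$ acts on the
$(p,q)$-part as $\frac12(\partial_t+q-p)$. The field $L$ is tangent to the
spheres and maps $H^{p,q}$ onto $H^{p+1,q-1}$, multiplying norms by
$\sqrt{q(p+1)}$. Let $\Pi$, $\Pi'$ be the projections onto its kernel
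$\bigoplus H^{p,0}$ and its cokernel $\bigoplus H^{0,q}$, and let $L^{-1}$ be its
partial inverse. These three operators are bounded on $L^2$ and commute with
$\partial_t$ and $SU(2)$. So they are bounded on $L^2_k$.

Let $a$ be closed. Then $(R+1)\Pi'a(L)=0$, so the $(0,q)$-part of $a(L)$ is
proportional to $|z|^{-q-2}$. This means that $\Pi'a(L)=|z|^{-2}f(\zeta)$ with
$f$ holomorphic. Put $\gamma_0(a):=f(\zeta)\theta$. It is determined by
$\Pi'a(L)$ on any one sphere, it vanishes on exact forms, and it is the identity
on $\cH$.

Solve $Rv=\Pi a(R)$ with $v=\Pi v$ and $v=0$ on the outer sphere. On the
$(p,0)$-part the solution is
$$v_p(t)=-2\int_t^{\log2}e^{p(t-t')}a(R)_p(t')\,dt' ,$$
which is $L^2$-bounded uniformly in $p$. By $SU(2)$-invariance and the equation,
$v\in L^2_k$. The function $u:=L^{-1}a(L)+v$ satisfies $Lu=(1-\Pi')a(L)$.
Closedness gives $RL^{-1}a(L)=(1-\Pi)a(R)$, hence $Ru=a(R)$. Therefore
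$a=\dv u+\gamma_0(a)$.\qed

\begin{lm} Near $0\in C^1\otimes\g^\C$ there are holomorphic maps
$a\mapsto\gamma(a)\in\cH\otimes\g^\C$ and $a\mapsto u(a)\in C^0\otimes\g^\C$,
vanishing at $0$, such that
$$\dv+a=e^{u(a)}\circ(\dv+\gamma(a))\circ e^{-u(a)}$$
for integrable $a$. The derivative of $\gamma$ at $0$ agrees with $\gamma_0$ on
closed forms. Both maps can be chosen equivariant for a given compact subgroup
of $G^\C$.
\end{lm}
\pf By Lemma 2.1.1 and the inverse function theorem, every small $a$ is uniquely
the transform by $e^u$ of $\gamma+a'$, with small $u\perp\ker\dv$,
$\gamma\in\cH\otimes\g^\C$ and $a'\perp Z^1$. Since $\dv\gamma=0$ and
$\gamma\wedge\gamma=0$, integrability gives
$\dv a'=-[\gamma,a']-a'\wedge a'$. But $\|a'\|\leq C\|\dv a'\|$, so $a'=0$.\qed

Now let $D_i(3)$ be finitely many disjoint coordinate balls of radius 3 in $X$,
with shells $\Sigma_i$. Put $\Omega:=X\setminus\bigcup D_i(1)$. Let $\beta$ be a
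cut-off function with compact support in $\bigcup D_i(2)$, equal to 1 near the
closures of the $D_i(1)$.

\begin{lm} Let $\cF$ be a holomorphic bundle on $X$, trivialized on the balls.
Over $\Omega$, the operator $\dv:C^0\to C^1$ has kernel $H^0(X,\cF)$. Its range
is closed, and has finite codimension in the kernel of
$\gamma_0:Z^1\to\bigoplus_i\cH^{{\rm rk}\,\cF}$. The ranges of $\gamma_0$ and of
$\dv:C^1\to C^2$ have finite codimension.
\end{lm}
\pf The kernel is given by Hartogs' theorem. If $\gamma_0(a)=0$, then $a=\dv u$
on the shells, and $a-\dv(\beta u)$ extends by zero to a closed form on $X$. So
the codimension of $\dv C^0$ in $\ker\gamma_0$ is at most $h^1(\cF)$, and this
implies that the range is closed. Extending $(0,2)$-forms to $X$, we see that
$\dv C^1$ has codimension at most $h^2(\cF)$.

Finally, let $\gamma\in\bigoplus_i\cH^{{\rm rk}\,\cF}$ be such that the extension
by zero of $\dv(\beta\gamma)$ is an exact form $\dv a'$ on $X$. This is a
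condition of finite codimension. The form $a'$ is exact near the closed unit
balls, so $\gamma_0(\beta\gamma-a')=\gamma$.\qed

\subsection{Normal forms and ADHM data}

Let $M(n)$ be the affine quotient by $GL(n,\C)$ of the variety of matrices
$$B_1,B_2\in{\rm End}(\C^n),\quad I:\C^N\to\C^n,\quad J:\C^n\to\C^N,\qquad
[B_1,B_2]+IJ=0 .$$
We recall the following facts ([D1]; [DK], 3.4; [N], chapters 2 and 3).

The points $b\in M(n)$ correspond to the pairs $(\cE,Z)$, where $\cE$ is a rank
$N$ bundle on $\P^2$ framed along the line at infinity $\ell$, and $Z$ is an
effective cycle in $\C^2$ with $c_2(\cE)+\deg Z=n$. For matrices with closed
orbit, the monad $\C^n\to\C^n\oplus\C^n\oplus\C^N\to\C^n$ with differentials
$$\sigma_1=(B_1-z_1,\ B_2-z_2,\ J)^t,\qquad \sigma_2=(z_2-B_2,\ B_1-z_1,\ I)$$
is the sum of a monad with cohomology $\cE$ and the Koszul complexes of the
points of $Z$. The sets $\{\deg Z\geq l\}$ are Zariski closed. Direct sum gives
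a holomorphic homeomorphism of $M(n-l)_{Z=0}\times S^l\C^2$ onto the stratum
$\{\deg Z=l\}$. The dilations of $\C^2$ make $M(n)$ a cone with vertex
$0=({\mathcal O}^N,n[0])$, and $GL(N,\C)$ acts by changing the framing.

\begin{lm} Near $\ell$ the framing of $\cE$ extends uniquely to a smooth frame
in which the holomorphic structure has the form $\dv+f(\zeta)\theta$, with $f$
holomorphic. In this \underline{normal} \underline{frame},
$$f(\zeta)\theta=\gamma(b):=-J(1-\zeta_1B_1-\zeta_2B_2)^{-2}I\,\theta\ .$$
The point $b$ is determined by $\gamma(b)$ and $Z$.
\end{lm}
\pf Put $Q=1-\zeta_1B_1-\zeta_2B_2$. For $e\in\C^N$ put $v=-Q^{-1}Ie$ and
$\epsilon(e)=(\zeta_2v,-\zeta_1v,e)$. Since $\zeta_1z_1+\zeta_2z_2=1$, we have
$\sigma_2\epsilon=0$. The map $\chi(v_1,v_2,e)=\zeta_1v_1+\zeta_2v_2$ satisfies
$\chi\sigma_1=-Q$ and $\chi\epsilon=0$. So $\epsilon$ is a frame of $\cE$, and it
extends the framing. Write $\dv\epsilon(e)=\sigma_1w+\epsilon(\gamma e)$. Applying
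$\chi$ gives $v\theta=-Qw$, and the third component gives $\gamma e=-Jw$. This
proves the formula.

A change of normal frame $u$ satisfies $\dv u=(uf-f'u)\theta$. So it is
holomorphic on the lines through $0$, and $u=1+\sum_{j\geq1}u_j$ with
$u_j(\lambda z)=\lambda^{-j}u_j(z)$. If $u_1=\dots=u_{j-1}=0$, then the entries
of $\dv u_j$ lie in $\cH$, so they vanish by Lemma 2.1.1. Then $u_j$ is
holomorphic of negative degree on $\C^2\setminus\{0\}$, hence zero. Thus $u=1$.
The last assertion follows from Hartogs' theorem.\qed

For two bundles on a ball $D$ which are identified over $\partial D$, let
$c(\cE',\cE;D)\in\Z$ be the relative second Chern number. We say that
$b_j=(\cE_j,Z_j)$ converges \underline{weakly} to $b=(\cE,Z)$ if there are a
finite set $F\subset\C^2$ containing $Z$, and smooth identifications of $\cE_j$
with $\cE$ over an exhaustion of $\P^2\setminus F$, such that:\\
i) the normal frames correspond on a fixed neighbourhood of $\ell$;\\
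ii) the $\dv$-operators converge in ${\cal C}^1_{\rm loc}$, and the $Z_j$
accumulate only at $F$;\\
iii) for every small ball $D$ around a point of $F$ and all large $j$,
$$c(\cE_j,\cE;D)+\deg Z_j|_D=\deg Z|_D\ .$$

\begin{lm} Weak convergence implies convergence in $M(n)$.
\end{lm}
\pf First, weak limits are unique. Two of them give isomorphisms $u_j$ over an
exhaustion of the complement of a finite set $F$. These are holomorphic for
convergent $\dv$-operators and equal the identity near $\ell$. If they were not
locally bounded, their maxima on suitable lines $\ell_j$, converging to a line
$\ell'$ which avoids $F$, would tend to infinity. After normalization we would
get a non-zero holomorphic section over $\ell'$ which vanishes near
$\ell'\cap\ell$, which is impossible. The same applies to $u_j^{-1}$. So a
subsequence converges to a holomorphic isomorphism, which extends over $F$. The
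two relative Chern numbers then agree, and iii) shows that the cycles agree.

Second, a sequence which converges in $M(n)$ has a subsequence which converges
weakly to the same limit. Choose convergent representatives of minimal norm
[KN]. Their monads converge, which gives i) and ii). The difference between the
$j$-th monad and $\cE$ defines a class in $K(D,\partial D)$ which, for large
$j$, equals the class defined by the limit monad. Each Koszul complex
contributes 1 to $c_2$, so we get iii).

It remains to show that a weakly convergent sequence is bounded. Otherwise a
subsequence, dilated by suitable factors $\lambda_j\to0$, converges to a point
$b'\neq0$. By i) and ii) the dilated sequence converges weakly to the vertex;
iii) is automatic when $F$ is one point. This contradicts the first two
steps.\qed

\subsection{Charts at ideal monopoles}

Fix an ideal monopole $p=(y_p,\sum n_ix_i)$ with stabilizer $K$. Choose
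arbitrarily small coordinate balls $D_i(3)$ centred at the $x_i$. On them choose
holomorphic trivializations of the $\hat G^\C$-bundle in which $K$ acts by
constants, for instance by radial transport for a $K$-invariant holomorphic
connection. If the cycle is zero, then $\Omega=X$.

The group of complex gauge transformations of class $C^0(\Omega)$ acts
holomorphically on the affine space
$$\cC:=y_p+C^1(\Omega,\g_P^\C)\oplus C^0(\Omega,W)\ .$$
By Lemma 2.1.3, $d_{y_p}$ has closed range and kernel $\kg^\C$. Choose closed
$K$-invariant complements $S$ of the range and $\kg^\perp$ of the kernel. Every
$y\in\cC$ near $y_p$ is uniquely
$$y=e^\xi(y_p+s)\ ,\qquad \xi\in\kg^\perp,\ s\in S\ \hbox{ small,}$$
and $\xi$, $s$ are holomorphic in $y$. Writing a gauge transformation near $K$
as $e^\xi k$ with $k\in K^\C$, we get:

\smallskip
\noindent(S) {\it If $g$ is close to $K$ and $g(y_p+s)=y_p+s'$ with $s,s'$
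small, then $g\in K^\C$. In particular the infinitesimal automorphisms of
$y_p+s$ lie in $\kg^\C$.}
\smallskip

A unitary gauge transformation between two points near $y_p$ is automatically
close to $K$. Indeed, as the points tend to $y_p$, such transformations
subconverge to a unitary automorphism of $y_p|_\Omega$, and this extends to $X$.

For $s=(a,\phi)\in S$ put $\gamma_i(s):=\gamma(a|_{\Sigma_i})$. Let $T$ be the
set of small $(s,b)\in S\times\prod M(n_i)$ such that
$$y_p+s\ \hbox{ is a holomorphic pair on }\Omega,\qquad
\gamma_i(s)=\gamma(b_i)\ \hbox{ for all } i .$$

\begin{lm} $T$ is a finite dimensional complex analytic germ with an action of
$K$.
\end{lm}
\pf Consider $j(s):=(F_A^{02},(\gamma_i(s))_i,\dv_A\Phi)$, where
$(A,\Phi)=y_p+s$. The same formula defines a map on $\cC$, whose derivative
kills the range of $d_{y_p}$. By Lemma 2.1.3 the first two components of this
derivative form a Fredholm operator on $C^1/\dv C^0$. The third one, as an
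operator in $\phi$, has closed range and finite dimensional kernel. So $d_0j$
has closed range and a finite dimensional kernel $H\subset S$.

Let ${\rm pr}$ be an invariant projection onto $H$. Then $(j,{\rm pr})$ has an
equivariant holomorphic left inverse $\varrho$ near $0$. The map
$(s,b)\mapsto({\rm pr}(s),b)$ identifies $T$ with the set of those
$(v,b)\in H\times\prod M(n_i)$ for which $s=\varrho(0,(\gamma(b_i))_i,0,v)$
satisfies ${\rm pr}(s)=v$ and the equations of $T$. These conditions are
holomorphic.\qed

We regard $T$ as a closed invariant analytic subset of a ball $\B$ in a unitary
$K$-module. Let $\varpi$ be the map given by homogeneous generators of the
invariant polynomials. We use the following facts ([KN], [He]).

Every fibre of $\varpi$ contains a unique closed $K^\C$-orbit. This orbit
contains the vectors of minimal norm, and is reached from any point $\tau$ of
the fibre as a limit $\lim_{t\to+\infty}e^{t\xi}\tau$ with $\xi\in i\kg$. Since
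$|e^{t\xi}\tau|^2$ is convex, two points of an orbit lying in a ball around $0$
are joined in that ball by a path $e^{t\xi}\tau$, followed by an element of $K$.
If $T'\subset\B$ is closed, analytic and $K$-invariant, then $K^\C T'$ is closed
and analytic in the saturated open set $K^\C\B$, it meets $\B$ in $T'$, and
$\varpi(T')$ is analytic near $0$.

Let $x=(y,Z)$ be an ideal monopole in a small neighbourhood $U$ of $p$, or an
ideal pair which is close to such a monopole on the same bundle. Then $Z$ lies
in $\bigcup D_i(1)$. There is a unitary identification over $\Omega$ for which
$y$ is close to $y_p$ and
$$c(E_y,E_p;D_i(1))+\deg Z|_{D_i(1)}=n_i\ .$$
This defines $s=s(x)\in S$. By Lemma 2.1.2 we can glue $E_y|_{D_i(2)}$ to the
bundle on $\P^2\setminus D(1)$ given by $\dv+\gamma_i(s)$. Together with
$Z|_{D_i(1)}$, the result is a point $b_i\in M(n_i)$ with
$\gamma(b_i)=\gamma_i(s)$. Put $\tau(x):=(s,b)$.

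If $x_j\to x$, then for suitable identifications $s(x_j)\to s(x)$, and the
points $b_i$ converge weakly; condition iii) is the Chern-Weil formula. By Lemma
2.2.2, $\tau(x_j)\to\tau(x)$. Since $\tau(p)=0$, we have $\tau(x)\in T$ if $U$ is
small. By (S) and Lemma 2.2.1, changing the identification or applying a small
complex gauge transformation moves $\tau(x)$ in its $K^\C$-orbit. Hence
$$\Theta(x):=\varpi(\tau(x))$$
is well defined and continuous. It is also \underline{locally}
\underline{invariant}. By this we mean that it is invariant under unitary
isomorphisms, and constant along every path $(e^{t\xi}y,Z)$ in its domain, where
$\xi$ is a section of $\g_P^\C$.

\begin{pr} For $x\in U$ the $K^\C$-orbits of $\tau(x)$ and of $s(x)$ are
closed. The map $\Theta$ is injective on $U$.
\end{pr}
\pf The group $K$ acts fibrewise, so only finitely many irreducible types occur
in $S$. Hence $s=s(x)$ lies in a finite dimensional submodule. We have to show
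that a limit of $e^{t\xi}s$, or of $e^{t\xi}\tau(x)$, with $\xi\in i\kg$, lies in
the orbit.

Write $y=g(y_p+s)$ over $\Omega$. The existence of the limit means that the
filtration of $E$ by increasing eigenvalues of $\xi$ is holomorphic for $y_p+s$,
and that the section has only components of weight $\leq0$. Transport the
filtration to $y$ by $g$. By Levi's extension theorem it extends over the balls
to a filtration by saturated subsheaves $\cF_1\subset\cF_2\subset\dots$. Their
first Chern classes are those given by $\xi$, because $H^2(X)\to H^2(\Omega)$ is
injective.

The filtration takes values in a compact $\hat G^\C$-orbit of flags, on which
$\hat G$ is transitive. So outside a finite set it is the eigenvalue filtration
of a section $\xi'$ of $i\g_P$ which is pointwise conjugate to $\xi$. By analytic
continuation, $\Phi$ has only components of $\xi'$-weight $\leq0$. Let
$t_1<t_2<\dots$ be the eigenvalues and $\pi_j$ the orthogonal projections onto
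the $\cF_j$. The Chern-Weil formula for saturated subsheaves ([S], Lemma 3.2)
gives
$$0=\langle m(y),\xi'\rangle=2\pi\,c(\xi)\cdot[\omega]
-\sum_j(t_{j+1}-t_j)\|\dv\pi_j\|^2+\int_X\langle\xi'\Phi,\Phi\rangle\ .$$
The first term vanishes by (\ref{zero}), and the others are $\leq0$. So $\xi'$ is
an infinitesimal automorphism of $y$.

By (S), $\xi'':=g^{-1}\xi'g$ belongs to $\kg^\C$ and fixes $s$. It defines the
same filtration as $\xi$, with the same eigenvalues, so $\xi''-\xi$ has negative
${\rm ad}_\xi$-weights. Therefore $\xi''=u^{-1}\xi u$ for some $u\in K^\C$ with
$e^{t\xi}ue^{-t\xi}\to1$. Then $\xi$ fixes $us$, and $\lim e^{t\xi}s=us$. By
Lemma 2.2.1, $\xi''$ also fixes the $b_i$. So $\lim e^{t\xi}\tau(x)=u\tau(x)$,
and both orbits are closed.

If $\Theta(x)=\Theta(x')$, it follows that $\tau(x')\in K^\C\tau(x)$. So the
cycles agree, and the pairs are isomorphic over $\Omega$. By Hartogs' theorem
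they are isomorphic over $X$, hence unitarily equivalent.\qed

Since $\cI$ is locally compact, we may shrink $U$ so that $\Theta$ is a
homeomorphism onto a closed subset of a small ball $\B'$. We call $(U,\Theta)$ a
\underline{chart}.

\subsection{Potentials}

For a closed real $(1,1)$-form $\eta$ put
$$Q_\eta(a):=\int i\,\tr(a^*\wedge a)\wedge\eta\ ,\qquad
\langle m_\eta(y),\xi\rangle:=\int\tr(iF_A\xi)\wedge\eta\ .$$
On tangent vectors $(a,\phi)$, the form $Q_\eta$ is evaluated on the first
component. We call $\eta$ \underline{admissible} if (\ref{zero}) holds with
$[\eta]$ in place of $[\omega]$, for all ideal monopoles and all $\xi\in i\kg$.

For $u$ unitary and $\xi$ Hermitian, Donaldson's functional is
$$\cD_\eta(y,ue^\xi):=2\int_0^1\langle m_\eta(e^{t\xi}y),\xi\rangle\,dt\ .$$
It is the integral of a Bott-Chern form against $\eta$. It satisfies
$\cD_\eta(y,g'g)=\cD_\eta(y,g)+\cD_\eta(gy,g')$, and for holomorphic families of
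integrable connections and gauge transformations
\begin{equation}\label{bc}
\partial_t\partial_{\bar t}\,\cD_\eta(y_t,g_t)
=Q_\eta(\partial_t(g_ty_t))-Q_\eta(\partial_ty_t)
\end{equation}
(see [D2], [M]). Only the data near the support of $\eta$ are involved.

Let $\eta$ be admissible. Write $\eta=\eta'+i\partial\dv\rho$, with $\rho$ smooth
and $\eta'=0$ near the closures of the balls $D_i(1)$. For an ideal pair
$x=(y,Z)$ as in 2.3, with $y|_\Omega=e^\xi(y_p+s)$, define
$$\kappa'(y):=Q_{\eta'}(s)+\cD_{\eta'}(y_p+s,e^\xi)\ ,\qquad
\kappa_p^\eta(x):=\kappa'(y)+4\pi^2\int_X\rho\,d\nu_x\ .$$
Note that $\kappa'$ is a smooth function near $y_p$ in $\cC$.

\begin{lm} $\kappa_p^\eta$ is invariant under unitary isomorphisms and
continuous on $U$. For Hermitian $\xi$, and for holomorphic families of ideal
pairs with $Z_t=\sum z_j(t)$, one has
\begin{align}
\textstyle\frac{d}{dt}\big|_{t=0}\,\kappa^\eta_p(e^{t\xi}y,Z)
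&=2\langle m_\eta(y),\xi\rangle\ ,\label{p1}\\
\partial_t\partial_{\bar t}\,\kappa^\eta_p(y_t,Z_t)
&=Q_\eta(\dot y_t)+4\pi^2\textstyle\sum_j\eta[\dot z_j]\ ,\label{p2}
\end{align}
where $\eta[\cdot]$ is the Hermitian form associated with $\eta$.
\end{lm}
\pf Let $\xi\in i\kg$ and $s=(a,\phi)$. Expand
$\langle m_{\eta'}(y_p+s),\xi\rangle$ in powers of $a$. The constant term
vanishes by admissibility, and the linear one by Stokes' theorem. The quadratic
term is $\frac12\frac{d}{dt}|_{t=0}Q_{\eta'}(e^{t\xi}s)$. Hence
$$Q_{\eta'}(ks)=Q_{\eta'}(s)+\cD_{\eta'}(y_p+s,k)\qquad(k\in K^\C).$$
By (S) and the cocycle rule, $\kappa'(gy)=\kappa'(y)+\cD_{\eta'}(y,g)$ for $g$
near $K$. This gives the invariance, and continuity is then clear.

Together with (\ref{bc}), it also gives the contributions of $\eta'$ to
(\ref{p1}) and (\ref{p2}). Under $e^{t\xi}$ the variation of $4\pi^2\nu_A$ is
$2i\partial\dv\,\tr(iF_A\xi)$, which gives the contribution of $\rho$ to
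(\ref{p1}). A holomorphic family defines a connection on the product of a disc
with $X$, with curvature
${\mathbb F}=F_{A_t}+dt\wedge\dot a-d\bar t\wedge\dot a^*$. The form
$\tr({\mathbb F}\wedge{\mathbb F})$ is closed of type $(2,2)$. Integrating
$i\partial\dv\rho\wedge\frac12\tr({\mathbb F}\wedge{\mathbb F})$ over $X$ gives
$Q_{i\partial\dv\rho}(\dot a)\,i\,dt\wedge d\bar t$. Finally
$i\partial\dv\rho=\eta$ near $Z$.\qed

We put $\kappa_p:=\kappa_p^\omega+\|\Phi\|^2$. Its derivative along
$e^{t\xi}$ is $2\langle m(y),\xi\rangle$, and its Levi form is
$\|\dot y\|^2+4\pi^2\sum\omega[\dot z_j]$. Unmarked norms are $L^2$-norms on $X$
from now on.

Let $y_0=(A,\Phi_0)$ be a monopole on any oriented bundle. Apply the above
constructions to it with zero cycle, $\Omega=X$ and $S=\ker d_{y_0}^*$. Then $H$
is the space of \underline{harmonic} vectors $v=(a,\phi)$, defined by the
elliptic system
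\begin{equation}\label{harm}
\dv_Aa=0\ ,\qquad\dv_A\phi+a\Phi_0=0\ ,\qquad d_{y_0}^*v=0\ .
\end{equation}
Subtract from the potential the function
$\|\Phi_0\|^2+2{\rm Re}\langle\phi,\Phi_0\rangle$ of $s(y)=(a,\phi)$, which is
$K^\C$-invariant and pluriharmonic. Call the result $\kappa_0$. Then
$\kappa_0(y_0+s)=\|s\|^2$.

\begin{lm} To every holomorphic pair $y$ near $y_0$ one can assign a monopole
$y^\flat$, tending to $y_0$ as $y\to y_0$, such that:\\
i) if $f$ is continuous and locally invariant on a given neighbourhood of $y_0$,
then $f(y^\flat)=f(y)$ on a smaller one, independent of $f$;\\
ii) for some $v\in H$ which tends to $0$,
$$y^\flat=y_0+v+o(\|v\|)\ \hbox{ in }\cC\ ,\qquad
\kappa_0(y^\flat)=\|v\|^2+o(\|v\|^2)\ .$$
If $K$ is finite, one can take for $v$ the harmonic part of $s(y)$.
\end{lm}
\pf The derivative of $\xi\mapsto m(e^\xi y_0)$ is $2d_{y_0}^*d_{y_0}$. By the
implicit function theorem there is a unique small Hermitian $\xi(s)\perp i\kg$,
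smooth in $s\in S$, such that $\tilde s:=e^{\xi(s)}(y_0+s)$ satisfies
$m(\tilde s)\in i\kg$. Since $dm$ vanishes on $S$, we have $\xi(s)=O(|s|^2)$.
For $s\in T$ with harmonic part $v$ we have $s=v+O(\|v\|^2)$. So $\tilde s$
satisfies the estimates in ii).

Minimize $\kappa_0(\tilde s)$ over the intersection of the closure of
$K^\C s(y)$ with a fixed small closed ball in $T$. By ii), a minimum point $s$
satisfies $\|s\|\leq2\|s(y)\|$, so it is interior. Put $\mu:=m(\tilde s)$. The
curve $t\mapsto\widetilde{e^{t\mu}s}$ has the form $g_t\tilde s$ with
$\dot g_0=\mu+o(1)\|\mu\|$. By (\ref{p1}), the derivative of $\kappa_0$ along it
is $2\|\mu\|^2(1+o(1))$. So $\mu=0$, and we put $y^\flat:=\tilde s$.

We pass from $y$ to $y^\flat$ by paths $e^{t\xi}$ which stay near $y_0$, by
elements of $K$, and by a limit. This gives i).\qed

\subsection{Test families}

\begin{dt} A \underline{test} \underline{family} is a germ at $t=0$ of a family
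of ideal pairs $(y_t,Z_t)$ on a fixed bundle, where $y_0$ is a monopole, $y_t$ is
of class $L^2_k$ and holomorphic in $t$, and $Z_t=\sum z_j(t)$ with holomorphic
$z_j$. We put $x_t:=[y_t^\flat,Z_t]\in\cI$.
\end{dt}

In a chart, let $T_l\subset T$ be the analytic subset where the cycles of the
$b_i$ have total degree $\geq l$, and put $Y_l:=\varpi(T_l)\cap\B'$. Since the
orbit of $\tau(x)$ is closed, $\Theta(x)\in Y_l$ iff $\deg Z\geq l$.

\begin{lm}\ \\
1. For a test family with $x_0\in U$, the map $t\mapsto\Theta(x_t)$ is
holomorphic.\\
2. Let $c$ be a holomorphic germ of a curve in $Y_l\setminus Y_{l+1}$ with
$c(0)=\Theta(x)$, $x\in U$. Then there are $e\geq1$ and a test family with
$x_0=x$ and $\Theta(x_t)=c(t^e)$.
\end{lm}
\pf 1. By Lemma 2.4.2, $\Theta(x_t)=\Theta(y_t,Z_t)$. The slice coordinate $s_t$
is holomorphic. The bundle part $b'_i(t)$ of $b_i$ is continuous, and by Lemma
2.2.1 its graph is the analytic set $\gamma(b_i')=\gamma_i(s_t)$. So it is
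holomorphic.

2. The closure of $\{(t,\tau)\,|\ t\neq0,\ \tau\in K^\C T_l,\ \varpi(\tau)=c(t)\}$
is analytic and $K^\C$-invariant. Over $t=0$ it contains a limit of vectors of
minimal norm, hence the closed orbit of $\tau(x)$. After a substitution
$t\mapsto t^e$, curve selection gives a holomorphic lift $(s_t,b_t)$ of $c$
through $\tau(x)$. By semicontinuity each $b_{i,t}$ stays in one stratum. So,
after another substitution, it consists of a holomorphic family of bundles and
of holomorphically moving points. The latter define $Z_t$.

Trivialize this family of bundles near the closed ball of radius 2. This gives
$\gamma(b_{i,t})=f_t^{-1}\dv f_t$ on $\Sigma_i$, with $f_t$ holomorphic in $t$.
The left side has values in $\g^\C$, so $f_t$ induces a holomorphic map to the
affine variety $GL(N,\C)/G^\C$. This map extends over the ball, and lifts to
$GL(N,\C)$ by the Oka-Grauert principle, jointly in $t$. So we may assume that
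$f_t$ has values in $G^\C$.

By Lemma 2.1.2, the connection part of $s_t$ on $\Sigma_i$ is then
$g_t^{-1}\dv g_t$, where $g_t=g_0e^{\xi_t}$, $\xi_t$ is holomorphic in $t$, and
$\xi_0=0$. The connection of $e^{\beta\xi_t}(y_p+s_t)$ is independent of $t$ near
$\partial\Omega$. Apply the fixed gauge transformation which takes $y_p+s_0$ to
the monopole of $x$. Extend the connections over the balls by the connection of
$x$, and the sections by Hartogs' theorem. We get a test family, and by Lemma
2.2.1, $\tau(y_t,Z_t)\in K^\C(s_t,b_t)$.\qed

\begin{thry} $\cI$ has a structure of weakly normal complex space, for which a
continuous function $f$ is holomorphic iff $f(x_t)$ is holomorphic for all test
families. The subsets given by $\deg Z\geq l$, by $\varphi=0$, by $\psi=0$, and
by $\dim K>0$ are closed analytic. The moduli space $\cM$ is Zariski open, and
$\overline\cM$ is analytic.
\end{thry}
\pf By Lemma 2.5.2, the preimage of the closed set $\Theta(U)$ under a
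holomorphic disc in $Y_l\setminus Y_{l+1}$ is open. Two points of a connected
complex space are joined by a chain of discs. So $\Theta(U)$ meets
$Y_l\setminus Y_{l+1}$ in a union of connected components. The closure of such a
union is a union of irreducible components of $Y_l$. Hence $\Theta(U)$ is
analytic.

Give $U$ the structure of the weak normalization of $\Theta(U)$. A continuous
function is then holomorphic iff it is holomorphic on the dense Zariski open set
$U^\circ$ of regular points near which $\deg Z$ is constant. By Lemma 2.5.2 this
is equivalent to the stated condition, which does not mention the chart. So the
local structures agree.

Each of the listed conditions defines an invariant closed analytic set
$T'\subset T$. By Proposition 2.3.2, the corresponding subset of $U$ is
$\Theta^{-1}(\varpi(T'))$. Finally, $\cM$ is open and closed in $\{Z=0\}$.\qed

\begin{re} If $p$ has zero cycle, $T$ is the Kuranishi space of the holomorphic
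pair, and by Lemma 2.4.2 the chart covers a neighbourhood of $0$ in
$\varpi(T)$. So on the irreducible locus we recover, up to weak normalization,
the usual complex structure of the moduli space of stable pairs.
\end{re}

A function is called pluriharmonic if it is locally the real part of a
holomorphic function. We abbreviate plurisubharmonic to psh.

\begin{lm} Let $u$ be a continuous real function on an open subset of $\cI$.\\
1. If $u(x_t)$ has, for every test family, a harmonic minorant which agrees with
it at $t=0$, then $u$ is psh.\\
2. If $u(x_t)$ is harmonic for every test family, then $u$ is pluriharmonic.\\
The same holds on $\cI\times\C$, with families $(x_t,w_t)$.
\end{lm}
\pf By Lemma 2.5.2, $u$ is psh, respectively pluriharmonic, on $U^\circ$. By
continuity the same holds for its pull-back to a resolution $\tilde U\to U$.

1. Every disc in $U$ lifts locally after a ramified base change. So $u$ is
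subharmonic on all discs, hence psh by [FN], Theorem 5.3.1.

2. Near each point of the compact fibre over $x$, write $u={\rm Re}f$ with
${\rm Im}f=0$ at that point. These germs are locally constant on the fibre, so
they patch near it. On $\tilde U\times_U\tilde U$ the function $f(a)-f(a')$ is
holomorphic with zero real part. So it is locally constant, and it vanishes near
the fibre over $x$. Thus $f$ descends to a continuous function, which is
holomorphic by weak normality.\qed

Together with Lemma 2.4.2 this gives a principle which we use several times.

\smallskip
\noindent(P) {\it A locally invariant function of ideal pairs, which is
continuous (also in the Uhlenbeck topology) and is holomorphic, respectively
harmonic, along holomorphic families, restricts to a holomorphic, respectively
pluriharmonic, function on $\cI$.}
\smallskip

In particular, by (\ref{p1}) and (\ref{p2}), the differences
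$\kappa_p-\kappa_{p'}$ are pluriharmonic.

\section{K\"ahler metrics and projectivity}

\subsection{Extending the $L^2$-metric}

\begin{pr} Every $p\in\cI$ has a neighbourhood $U$ with an injective holomorphic
map $f:U\to\C^n$, such that $\kappa_p-\varepsilon|f|^2$ is psh for some
$\varepsilon>0$.
\end{pr}
\pf We use two kinds of real functions:\\
a) ${\rm Re}\,q(s(x))$, where $q$ is a continuous $K$-invariant polynomial on
$S$;\\
b) the potentials $\kappa_p^\eta$ with $\eta=0$ and $\rho=\beta\,{\rm Re}\,q$,
where $q$ is a polynomial of degree $\leq n_i$ on one of the balls $D_i(3)$.\\
All of them are pluriharmonic, by (P).

By Proposition 2.3.2, the functions a) determine the orbit of $s(x)$, hence the
monopole. Once the monopole is known, the functions b) give the power sums of the
points of $Z$, hence $Z$. The equations $q(s(x))=q(s(x'))$ define an analytic
subset of $U\times U$, and finitely many of them suffice near $(p,p)$. So, after
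shrinking $U$, finitely many of our functions $u_j={\rm Re}f_j$ separate its
points. Put $f=(f_j)$.

Consider a test family through any point $x_0\in U$. Let $v_t$ be the harmonic
vector given by Lemma 2.4.2 at $y_0$, and put
$$\delta_t^2:=\|v_t\|^2+\sum|z_j(t)-z_j(0)|^2 .$$
We claim that for small $t$
\begin{equation}\label{lip}
|u_j(x_t)-u_j(x_0)|\leq C\delta_t\ ,
\end{equation}
where $C$ depends neither on the family nor on $x_0$. The dependence on the
cycle is clearly Lipschitz. By Lemma 2.4.2 ii), it remains to bound the
derivative of $u_j$ in a harmonic direction $v=(a,\phi)$ by $C\|v\|$.

If $U$ is small, the monopoles in $U$ are uniformly bounded, with any given
number of derivatives, on a fixed neighbourhood of $\Omega$. Interior estimates
for (\ref{harm}) then bound the norm of $v|_\Omega$ in $\cC$ by $C\|v\|$. This
settles the functions a) and the term $\kappa'$ in b), which are smooth near
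$y_p$ in $\cC$. After an integration by parts, the derivative of
$\int\rho\,\nu_A$ is bounded by $C\sup|d\rho|\,\|a\|\,\|F_A\|$. Since $\|F_A\|$
is bounded on $U$, this proves (\ref{lip}).

The function $\kappa_p(y,Z)-\kappa_0(y)-4\pi^2\sum\rho(z_j)$ does not depend on
$Z$. By (\ref{p1}) and (\ref{p2}) it is locally invariant, and harmonic along
$y_t$. By Lemma 2.4.2 i),
\begin{equation}\label{main}
\kappa_p(x_t)=\kappa_0(y_t^\flat)+4\pi^2\sum\rho(z_j(t))
+\hbox{a harmonic function of }t .
\end{equation}
Here $\rho$ is a potential of $\omega$ on the closed unit balls. By Lemma 2.4.2
ii) and Taylor's formula, there is a uniform $c>0$ such that
$\kappa_p(x_t)-c\delta_t^2$ has a harmonic minorant which agrees with it at $0$.

The functions $u_j^2$ and $(u_j-u_j(x_0))^2$ differ by a pluriharmonic function.
So (\ref{lip}) and Lemma 2.5.5 show that $\kappa_p-2\varepsilon\sum u_j^2$ is psh
for some $\varepsilon>0$. Finally, $2\sum u_j^2-|f|^2$ is pluriharmonic.\qed

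We recall the theorem of Varouchas ([V], Theorem 1). Suppose that a complex
space is covered by open sets carrying continuous strictly psh functions with
pluriharmonic differences. Then one can add a global continuous function so that
all of them become smooth and strictly psh. In particular the space is K\"ahler.

\begin{thry} The functions $\kappa_p$ are continuous psh local potentials on
$\cI$. At the regular irreducible points of $\cM$ they are potentials of the
$L^2$-metric. There is a continuous function $\chi$ on $\cI$ such that all
$\kappa_p+\chi$ are smooth and strictly psh. In particular $\cI$ is a K\"ahler
space.
\end{thry}
\pf The first assertion has been proved. If $K$ is finite and $Z=0$, then
(\ref{main}) and Lemma 2.4.2 show that the Levi form of $\kappa_p$ along a test
family is the squared norm of the harmonic part of $\dot y_0$. This is the second
assertion.

Take $U$ and $f$ as in Proposition 3.1.1. After shrinking, $f$ is a
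homeomorphism onto a closed subset of a ball, and $U$ has a bounded holomorphic
embedding $g$. Let $\vartheta$ be a cut-off function on this ball with
$\vartheta(f(p))\neq0$. By the Cauchy-Schwarz inequality,
$$i\partial\dv\big(\vartheta(f)^2|g|^2\big)\geq
\tfrac12\vartheta(f)^2\,i\partial\dv|g|^2-C\,i\partial\dv|f|^2 .$$
Let $\chi_U$ be a small positive multiple of $\vartheta(f)^2|g|^2$, extended by
zero. All functions $\kappa_{p'}+\chi_U$ are psh, and they are strictly psh where
$\vartheta(f)\neq0$. Choose a locally finite family $(U_j)_{j\geq1}$ for which
these sets cover $\cI$. Adding $\sum2^{-j}\chi_{U_j}$ makes all potentials
strictly psh, and the theorem of Varouchas applies.\qed

\subsection{The compactification at infinity}

The circle acts continuously on $\cI$ by $\Phi\mapsto\lambda\Phi$. It preserves
test families, so it acts by biholomorphisms. Hence it is generated by a
holomorphic vector field [K]. The map $h$ is holomorphic by (P), and it is proper
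and equivariant. So this vector field is complete in complex time, and we get a
holomorphic $\C^*$-action. By the identity theorem, for $\lambda$ near 1,
\begin{equation}\label{act}
\lambda\cdot[A,\Phi,Z]=[(A,\lambda\Phi)^\flat,Z]\ .
\end{equation}

Let $\C^*$ act on $\C$ with weight 1, and put
$$\cI':=\{(x,w)\in\cI\times\C\,|\ (h(x),w)\neq0\}\ ,\qquad
\hat\cI:=\cI'/\C^* .$$
The map $(h,w):\cI'\to\C^{d+1}\setminus\{0\}$ is proper, and its components $h_j$
have positive weights $e_j$. So the action is proper, and $\hat\cI$ is a
Hausdorff complex space. Near the class of a point $o$ with $h_j(o)\neq0$ it is
$\Lambda/\Gamma$, where $\Lambda$ is a neighbourhood of $o$ in
$\{h_j=h_j(o)\}$ and $\Gamma$ is the finite stabilizer of $o$. The Zariski open
subset $\{w\neq0\}$ is $\cI$, and it is everything if $h=0$.

\begin{thry} $\hat\cI$ is a compact K\"ahler space.
\end{thry}
\pf Define $r>0$ on $\cI'$ by $\sum|h_j|^2r^{-2e_j}=1$. The set $\{r=1\}$ is
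compact and meets every orbit, so $\hat\cI$ is compact.

Fix $o=(p,w_0)$ with $r(o)=1$ and $h_j(o)\neq0$. Let $(A,\Phi,Z)$ be an ideal
pair such that $(A,\Phi,Z,w)$ is close to the circle $S^1o$. There are exactly
$|\Gamma|$ numbers $\lambda$ for which $(A,\lambda\Phi,Z,\lambda w)$ is close to
$o$ and has the same coordinate $h_j$ as $o$. Let $\hat\kappa_o^\eta$ be the mean
of the values $\kappa_p^\eta(A,\lambda\Phi,Z)$.

The numbers $\lambda$ are gauge invariant and holomorphic in families, and they
do not affect $(A,Z)$. So $\hat\kappa_o^\eta$ satisfies (\ref{p1}) and
(\ref{p2}). It is also unchanged when $(\Phi,w)$ is multiplied by a scalar. By
(P), its restriction to $\cI'$ differs from the $\kappa_{p'}^\eta$ by
pluriharmonic functions. By (\ref{act}) and Lemma 2.4.2, the differences
$\hat\kappa_o^\eta-\hat\kappa_{o'}^\eta$ are $\C^*$-invariant near $\{r=1\}$.

By Theorem 3.1.2, the functions
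$$\phi_o:=\hat\kappa_o^\omega+\|\Phi\|^2+\chi+|w|^2$$
are smooth and strictly psh near $S^1o$. This remains true when $\chi$ is
replaced by its $S^1$-average, and then they are $S^1$-invariant. For $C>0$ put
$$\psi_o(x,w):=\phi_o\big(r^{-1}\cdot(x,w)\big)
+C\log\frac{r^2}{|h_j|^{2/e_j}}\ .$$
These functions are smooth and $\C^*$-invariant, and their differences are
pluriharmonic.

Embed $\Lambda$ locally, with $(h,w)$ among the coordinates. The function
$\phi_o(\lambda\cdot(x,w))$ on $\C^*\times\Lambda$ has a smooth strictly psh
extension near $(1,o)$. Substituting $\lambda=1/r$, we get an extension of the
first term of $\psi_o$ which is strictly psh along the fibres of $(h,w)$.

On $\C^{d+1}\setminus\{0\}$ the Levi form of $\log r$ has the orbit direction as
kernel and is otherwise positive, because $\{r=1\}$ is a sphere. So the second
term is strictly psh on the hyperplane $\{h_j=h_j(o)\}$. Hence, for large $C$,
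$\psi_o$ is strictly psh on $\Lambda$ near $o$. By compactness one value of $C$
serves for a finite cover. The $\psi_o$ descend to continuous strictly psh
functions on the $\Lambda/\Gamma$, and we apply the theorem of Varouchas once
more.\qed

\subsection{Projective surfaces}

\begin{lm} Let $\omega_0$, $\omega_1$ be K\"ahler forms such that
$[\omega_1-\omega_0]$ is orthogonal to $NS(X)$. Then the corresponding spaces
$\cI$ are biholomorphic, by the map which preserves the cycle and the
isomorphism class of the holomorphic pair. The same holds for $\hat\cI$.
\end{lm}
\pf Join the two forms by a segment $\omega_\lambda$, and let
${\mathbb I}=\bigcup\{\lambda\}\times\cI_\lambda$ carry the Uhlenbeck topology.
The map $(\lambda,h)$ is proper, and (\ref{zero}) for one value of $\lambda$
implies it for all values.

A monopole $y$ for one value can be deformed, in its complex orbit, to a monopole
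for all nearby values. Indeed, the implicit function theorem gives a small
$K$-invariant $\xi_\lambda$ with $\mu:=m_\lambda(e^{\xi_\lambda}y)\in i\kg$. The
pair $e^{\xi_\lambda}y$ is fixed by $K$, so
$\|\mu\|^2=2\pi\,c(\mu)\cdot[\omega_\lambda]=0$.

A chart $\Theta$ centred at $p\in\cI_{\lambda_0}$ is defined and continuous on a
neighbourhood of $(\lambda_0,p)$ in ${\mathbb I}$. The proof of Proposition 2.3.2
applies to $\omega_\lambda$-monopoles, since (\ref{zero}) holds for
$\omega_\lambda$. So $(\lambda,\Theta)$ maps a neighbourhood homeomorphically
onto a closed subset of $J\times\B'$, where $J$ is an interval. Points with the
same $\Theta$ have isomorphic pairs and equal cycles. By the previous paragraph,
the image meets each $J\times\{c\}$ in an open set. So it is a product
$J\times\Theta(U)$. For each $\lambda$, the map $\Theta$ is holomorphic by Lemma
2.5.2, hence it is the weak normalization of $\Theta(U)$.

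These product neighbourhoods and the properness of $(\lambda,h)$ show that every
point continues over all of $[0,1]$. The resulting bijection is locally a finite
composition of biholomorphisms. It commutes with $h$ and with $S^1$, hence with
$\C^*$.\qed

\begin{lm} Let $L$ be a very ample Hermitian line bundle on $X$ whose Chern form
$\eta$ is admissible. Then there are $n>0$ and a line bundle on $\hat\cI$, with
transition functions $g_{oo'}$ on a finite cover, such that up to a
pluriharmonic coboundary
$$-\log|g_{oo'}|^2=\frac n\pi\,(\hat\kappa_o^\eta-\hat\kappa_{o'}^\eta)\ .$$
\end{lm}
\pf Let $C\subset X$ be a smooth curve, and let $\cL_C$ be the Chern-Simons line
of the $SU(2N)$-connection $A\oplus\bar A$ on $C$. We use the following facts
[F].

The lines $\cL_C$ form a gauge equivariant Hermitian holomorphic line bundle on
the space of connections on $C$. Its curvature and its moment map correspond to
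$\frac1\pi Q_{[C]}$ and $\frac1\pi m_{[C]}$, where $[C]$ is the current of
integration. A 3-chain $\Xi$ with $\partial\Xi=C-C'$ gives an isometry
${\rm cs}_\Xi:\cL_{C'}\to\cL_C$. Its logarithmic covariant derivative is
$$2\pi i\int_\Xi\vartheta\ ,\qquad\hbox{where }\
\vartheta:=\frac1{2\pi^2}\tr(\dot A\wedge F_A)\ ,\quad
d\vartheta=2\dot\nu_A\ .$$
Adding a boundary $\partial\Xi'$ to $\Xi$ multiplies it by
$\exp(4\pi i\int_{\Xi'}\nu_A)$.

Let $x$ be an ideal pair, and let $\sigma\in H^0(L)$ have a smooth zero curve $C$
which avoids $Z$. Give $\cL_C$ the norm
$$\|\cdot\|^2:=|\cdot|^2\exp\Big(2\int\log|\sigma|^2d\nu_x\Big)\ .$$
For a second such section $\sigma'$ put $f=\sigma/\sigma'$. Choose a branch of
$\log f$, cut along the preimage $\Xi$ of a generic ray from $\infty$ to $0$
which avoids $f(Z)$. Then
\begin{equation}\label{glue}
\exp\Big(-2\int\log f\,d\nu_x\Big)\,{\rm cs}_\Xi:\ \cL_{C'}\longrightarrow\cL_C
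\end{equation}
is an isometry for the new norms. Changing $\log f$ by $2\pi i$ times an integer
valued function changes $\Xi$ by the corresponding boundary. The two factors
compensate, because the weights of $Z$ are integers. So (\ref{glue}) is
independent of the choices and satisfies the cocycle condition. It is continuous
in the Uhlenbeck topology, since $\Xi$ avoids $Z$. By Stokes' theorem its
logarithmic derivative with respect to $A$ is
$$\Big(\int_Xd\log f\wedge\vartheta-2\pi i\int_\Xi\vartheta\Big)
+2\pi i\int_\Xi\vartheta=\int_Xd\log f\wedge\vartheta\ .$$
For integrable $A$ this involves only $\dot A^{01}$. So (\ref{glue}) is
holomorphic along holomorphic families of ideal pairs. We have obtained a
Hermitian line $\cL(A,Z)$ which is independent of $\sigma$.

Given $p$, choose $C$ and the balls so that $C$ lies in the interior of
$\Omega$. By the Poincar\'e-Lelong formula, $\eta=[C]+i\partial\dv\rho$ with
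$\rho=-\frac1{2\pi}\log|\sigma|^2$. Lemma 2.4.1 holds for this decomposition with
the same proof, and using it changes the potentials only by a coboundary. All
connections on a curve are integrable, so the formulas for $\kappa'$ now hold on
a whole neighbourhood of $y_p$ in $\cC$. There the metric
$|\cdot|^2e^{\kappa'/\pi}$ on $\cL_C$ is flat and has zero moment map.

Let $\epsilon$ be a parallel unit section for this metric. It is holomorphic,
and $-\log\|\epsilon\|^2=\kappa_p^\eta/\pi$. It is invariant under small unitary
gauge transformations, so $K$ acts on it by a character of finite order. Thus a
power of $\epsilon$ is independent of the identification over $\Omega$.

Take a finite cover and a sufficiently divisible $n$. Let $\hat\epsilon_o$ be the
product of the elements $\epsilon^{n/|\Gamma|}(A,\lambda\Phi,Z)$ over the numbers
$\lambda$ of section 3.2. It is a section of $\cL^n$. The quotients
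$g_{oo'}:=\hat\epsilon_o/\hat\epsilon_{o'}$ are continuous, holomorphic along
holomorphic families, unchanged by scaling, and have the stated modulus. This
modulus is locally invariant. A holomorphic function of constant modulus is
constant, so $g_{oo'}$ is locally invariant too. By (P) and (\ref{act}), the
$g_{oo'}$ form a holomorphic cocycle on $\hat\cI$.\qed

\begin{thry} If $X$ is projective, then $\hat\cI$ is projective for every
K\"ahler metric on $X$. In particular $\cM$ and $\cI$ are quasi-projective.
\end{thry}
\pf The orthogonal projection of $[\omega]$ to $NS(X)_\R$ is positive on all
curves. By the Hodge index theorem it has positive square. So it is an ample real
class, and by Lemma 3.3.1 we may assume $[\omega]\in NS(X)_\R$.

Each space $i\kg$ is spanned by generators of circles, and for these $c(\xi)$ is
rational. So the admissible classes in $NS(X)_\R$ form a rational subspace. It
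contains $[\omega]$, hence it has a basis of very ample classes. By the
$\partial\dv$-lemma, $\omega$ is a real linear combination of Chern forms to
which Lemma 3.3.2 applies.

Consider the K\"ahler metric of Theorem 3.2.1. Up to a coboundary, its cocycle
$\psi_o-\psi_{o'}$ is a real linear combination of cocycles $\log|g|^2$ of line
bundles. These are the bundles of Lemma 3.3.2 and the one with transition
functions $h_j^{e/e_j}/h_{j'}^{e/e_{j'}}$, where $e=\prod e_j$. Choose smooth
metrics on them, and replace the coefficients by nearby rational numbers. Since
$\hat\cI$ is compact, we obtain a positive line bundle. By Grauert's embedding
theorem [G], $\hat\cI$ is projective.\qed

The hypothesis on $X$ is necessary as soon as $\cI$ contains a point $[y,Z]$ with
$Z\neq0$. Indeed, $z\mapsto[y,(\deg Z)z]$ is then an injective holomorphic map
from $X$ to $\cI$.

Returning to the equations of [T1], and to the notation of its Corollary 2.3.3,
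we obtain:

\begin{co} Let $a$ be integrable. The space of ideal $PU(2)$-monopoles and the
Uhlenbeck compactification of $\cM^\sigma_a$ are compact K\"ahler spaces, to
which the $L^2$-metric extends with continuous potentials. They are projective if
$X$ is projective. Each of them is the union of the closed analytic subsets
$\{\alpha=0\}$ and $\{\varphi=0\}$, which meet in its ideal instantons. Up to weak
normalization, these subsets contain
$$\cM^{st}(E\otimes K_X,\cL\otimes{\mathcal K}_X^{\otimes2})\qquad\hbox{and}
\qquad\cM^{st}(E^\vee,\cL^\vee)$$
as Zariski open subsets.
\end{co}

\bigskip
\centerline{\large\bf References}
\medskip
{\parindent 0cm \parskip 3pt

[BS] Biswas, I.; Schumacher, G.: {\it The Weil-Petersson current for moduli of
vector bundles and applications to orbifolds}, arXiv:1509.00304

[BuS] Buchdahl, N.; Schumacher, G.: {\it An analytic application of geometric
invariant theory}, arXiv:2008.04625

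[BTT] Buchdahl, N.; Teleman, A.; Toma, M.: {\it On the Donaldson-Uhlenbeck
compactification of instanton moduli spaces on class VII surfaces},
arXiv:1701.03339

[C] Chen, X.: {\it On Vafa-Witten equations over K\"ahler manifolds},
arXiv:2307.02964

[D1] Donaldson, S.: {\it Instantons and geometric invariant theory}, Commun.
Math. Phys. 93 (1984)

[D2] Donaldson, S.: {\it Anti-self-dual Yang-Mills connections over complex
algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985)

[D3] Donaldson, S.: {\it Compactification and completion of Yang-Mills moduli
spaces}, Lecture Notes in Math. 1410 (1989)

[DK] Donaldson, S.; Kronheimer, P.: {\it The geometry of four-manifolds}, Oxford
University Press 1990

[F] Freed, D.: {\it Classical Chern-Simons theory I}, Adv. Math. 113 (1995)

[FN] Forn{\ae}ss, J. E.; Narasimhan, R.: {\it The Levi problem on complex spaces
with singularities}, Math. Ann. 248 (1980)

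[G] Grauert, H.: {\it \"Uber Modifikationen und exzeptionelle analytische
Mengen}, Math. Ann. 146 (1962)

[GSTW] Greb, D.; Sibley, B.; Toma, M.; Wentworth, R.: {\it Complex algebraic
compactifications of the moduli space of Hermitian Yang-Mills connections on a
projective manifold}, Geom. Topol. 25 (2021)

[Ha] Hausel, T.: {\it Compactification of moduli of Higgs bundles}, J. Reine
Angew. Math. 503 (1998)

[He] Heinzner, P.: {\it Geometric invariant theory on Stein spaces}, Math. Ann.
289 (1991)

[K] Kaup, W.: {\it Infinitesimale Transformationsgruppen komplexer R\"aume},
Math. Ann. 160 (1965)

[KMT] Kool, M.; Manschot, J.; Thomas, R.: {\it A $(-2)$-shifted symplectic
structure for the $PU(r)$ monopole equations}, arXiv:2612.15810

[KN] Kempf, G.; Ness, L.: {\it The length of vectors in representation spaces},
Lecture Notes in Math. 732 (1979)

[Li] Li, J.: {\it Algebraic geometric interpretation of Donaldson's polynomial
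invariants}, J. Diff. Geom. 37 (1993)

[LS] Liu, K.; Shen, Y.: {\it Limits of hyperk\"ahler manifolds and moduli spaces
of sheaves on K3 surfaces}, arXiv:2605.18065

[LT] L\"ubke, M.; Teleman, A.: {\it The universal Kobayashi-Hitchin
correspondence on Hermitian manifolds}, Mem. Amer. Math. Soc. 183 (2006)

[M] Mundet i Riera, I.: {\it A Hitchin-Kobayashi correspondence for K\"ahler
fibrations}, J. Reine Angew. Math. 528 (2000)

[N] Nakajima, H.: {\it Lectures on Hilbert schemes of points on surfaces}, Amer.
Math. Soc. 1999

[OST] Okonek, Ch.; Schmitt, A.; Teleman, A.: {\it Master spaces for stable
pairs}, Topology 38 (1999)

[S] Simpson, C.: {\it Constructing variations of Hodge structure using
Yang-Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1
(1988)

[Sz] Sz\'ekelyhidi, G.: {\it The K\"ahler-Ricci flow and K-polystability}, Amer.
J. Math. 132 (2010)

[T1] Teleman, A.: {\it Non-abelian Seiberg-Witten theory and stable oriented
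pairs}, alg-geom/9609020

[T2] Teleman, A.: {\it Moduli spaces of $PU(2)$-monopoles}, math/9906163

[T3] Teleman, A.: {\it Families of holomorphic bundles}, arXiv:0704.2629

[U1] Uhlenbeck, K.: {\it Connections with $L^p$ bounds on curvature}, Commun.
Math. Phys. 83 (1982)

[U2] Uhlenbeck, K.: {\it The Chern classes of Sobolev connections}, Commun. Math.
Phys. 101 (1985)

[V] Varouchas, J.: {\it K\"ahler spaces and proper open morphisms}, Math. Ann.
283 (1989)

[W] Witten, E.: {\it Monopoles and four-manifolds}, Math. Res. Letters 1 (1994)

[Z] Zhou, K.: {\it Algebraic limits of Hermitian-Yang-Mills connections on
K\"ahler surfaces}, arXiv:2610.01221

}

\end{document}
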